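\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Pri}{\boldsymbol{\Delta}}
\newcommand{\HT}{\overline{\boldsymbol{\Delta}}}
\newcommand{\HTc}{\widehat{\overline{\boldsymbol{\Delta}}}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Hdg}{\mathrm{Hdg}}
\newcommand{\mmm}{\mathfrak{m}}
\newcommand{\nnn}{\mathfrak{n}}
\newcommand{\qqq}{\mathfrak{q}}

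\begin{document}

\title{Formal regularity and $F$-smoothness of valuation rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
$F$-smoothness is a form of regularity for non-noetherian rings, defined by B. Bhatt and A. Mathew in terms of absolute prismatic cohomology. We prove that every valuation ring is $F$-smooth. This was known in characteristic $p$, for discrete valuation rings, and over a perfectoid base. Following an idea of S. Alvite, N. G. Barral and J. Majadas, we measure regularity by Andr\'e-Quillen homology and descend it from a perfectoid cover. It follows that suitable quotients of a countable valuation ring of mixed characteristic are also quotients of valuation rings of characteristic $p$. We then show that the complexes which govern $F$-smoothness, restricted to a divisor $\varpi=0$, depend only on the ring modulo $\varpi^{p+1}$. As a consequence, the comparison between syntomic cohomology and $p$-adic vanishing cycles holds for smooth schemes over any Pr\"ufer domain of characteristic zero.
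\end{abstract}

\maketitle
\setcounter{secnumdepth}{1}
\setcounter{section}{-1}
\tableofcontents

\section{Introduction}

If local uniformization holds, every valuation ring is a filtered colimit of regular rings, and so it has every property of regular rings that passes to such colimits. One of these properties is $F$-smoothness with respect to a prime $p$, introduced by B. Bhatt and A. Mathew in \cite{BM}. It asks that the Nygaard filtration on absolute prismatic cohomology behave as it does for a smooth algebra (Definition \ref{def.Fsmooth}). They prove that a $p$-complete noetherian ring is $F$-smooth if and only if it is regular, and that the syntomic cohomology of a $p$-torsion free $F$-smooth ring agrees in low degrees with the \'etale cohomology of its generic fibre. Whether all valuation rings are $F$-smooth has remained open, as far as we know. The question matters in motivic cohomology, where henselian valuation rings are the points of the cdh topology. For instance, some results of \cite{BEM} are conditional in mixed characteristic on a consequence of $F$-smoothness for valuation rings. We answer it:\\

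\noindent \textbf{Theorem \ref{main3}.} \textit{Every valuation ring is $F$-smooth.}\\

In characteristic $p$ the theorem follows from work of O. Gabber and L. Ramero \cite{GR} and from Gabber's Cartier isomorphism \cite[Appendix]{KST}; see also \cite{KM}. For discrete valuation rings, and whenever local uniformization is available, it follows from \cite{BM}. The closest earlier result is due to T. Bouis \cite{Bo}, who proves it for extensions of a perfectoid valuation ring. In mixed characteristic this hypothesis forces, among other things, the value of $p$ to be infinitely $p$-divisible. Bouis reduces to characteristic $p$ by deforming a quotient of the valuation ring over the tilt of the base, and we borrow this strategy. Without a perfectoid base it meets two difficulties. There is no flat relative cotangent complex to control the deformation, and there is no relative de Rham complex to carry the conclusion back to mixed characteristic.

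For the first difficulty we use the point of view of S. Alvite, N. G. Barral and J. Majadas \cite{ABM}. They call a local ring $(A,\mmm,k)$ formally regular (with the discrete topology) when the Andr\'e-Quillen module $\HH_2(A,k,k)$ vanishes. They descend this property along flat homomorphisms, in particular from perfectoid rings, by proving that the induced map on $\HH_2$ is injective. Residue fields are not enough for deformation theory, so we extend their notion to arbitrary coefficients on a divisor $\varpi=0$. The same kind of injectivity descends the extended notion from a perfectoid cover to any valuation ring, and this removes the obstructions to the deformation.

For the second difficulty we compare directly the absolute prismatic cohomology of two rings that agree modulo $\varpi^{p+1}$. There need not be any homomorphism between them, and their characteristics may differ.

In section 1 we define formal regularity along a divisor, prove its descent (Theorem \ref{descent}), and construct the valuation rings of characteristic $p$ that we need (Corollary \ref{cor.companion}). The section ends with a reformulation of $F$-smoothness in which no completion appears.

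Section 2 contains the comparison (Theorem \ref{main}). Its proof reduces by a K\"unneth formula to the polynomial ring $\ZZ[z]$, where it becomes a statement about weights.

In section 3 we deduce Theorem \ref{main3}, and we combine it with the main theorem of \cite{BM}:\\

\noindent \textbf{Corollary \ref{cor.syntomic}.} \textit{Let $X$ be a smooth scheme over a Pr\"ufer domain of characteristic zero and $j:X[1/p]\to X$ the inclusion. Then $\ZZ/p^r(i)_X\to Rj_*\mu_{p^r}^{\otimes i}$ is an isomorphism on cohomology sheaves in degrees $<i$. In degree $i$ it is injective, with image generated by symbols of units of $\mathcal{O}_X$.}

\section{Formal regularity and $F$-smoothness}

We fix a prime $p$. Rings are commutative. We write $\LL_{B|A}$ for the cotangent complex and $\HH_n(A,B,M)=\HH_n(\LL_{B|A}\otimes_BM)$ \cite{An}, \cite{Il}. Tensor products and limits of complexes are derived. If $X$ is a complex and $a$ a scalar, $X/a$ is the cone of multiplication by $a$; ordinary quotients of rings are written $A/aA$. The notation $X\in D^{\geq b}$ means that $\HH^a(X)=0$ for $a<b$.

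We will use the following theorem of Gabber and Ramero \cite[Theorem 6.5.12(i)]{GR}, in the form given in \cite[\S1]{ABM}: if $V\to V'$ is an extension of valuation rings, then
\begin{equation}\label{eq.GR}
\HH_n(V,V',M)=0\quad\text{for all $n\geq 2$ and all $V'$-modules $M$.}
\end{equation}

\subsection{Formal regularity along a divisor}

\begin{defn}\label{def.pair}
A \emph{pair} $(A,\varpi)$ is a ring $A$ with a non-zero-divisor $\varpi$ such that $p\in\varpi^2A$. Put $C=A/\varpi A$. The generator $p$ of $\HH_1(\ZZ,\FF_p,C)=(p)/(p^2)\otimes C$ gives a class in $\HH_1(\ZZ,C,C)$. Since $\LL_{C|A}=(\varpi)/(\varpi^2)[1]$, we have a Jacobi-Zariski exact sequence
\[ 0\to \HH_1(\ZZ,A,C)\to\HH_1(\ZZ,C,C)\to(\varpi)/(\varpi^2). \]
The class of $p$ goes to zero on the right, so it comes from a unique element $\pi_A\in\HH_1(\ZZ,A,C)$. We denote by $\LL_{A,\varpi}$ the cone of
\[ \pi_A:C[1]\to\LL_{A|\ZZ}\otimes_AC. \]
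We say that $A$ is \emph{formally regular along $\varpi$} if $\HH_n(\LL_{A,\varpi}\otimes_CM)=0$ for all $n\geq1$ and all $C$-modules $M$. Equivalently, $\LL_{A,\varpi}$ is quasi-isomorphic to $\HH_0(\LL_{A,\varpi})=\Omega_{A|\ZZ}/\varpi\Omega_{A|\ZZ}$ and this $C$-module is flat.
\end{defn}

\begin{lem}\label{lem.triangles}
Let $(A,\varpi)$ be a pair, $C\to k$ a homomorphism to a field, $A\to A'$ a flat homomorphism and $C'=A'/\varpi A'$. There are exact triangles\\
(i) $\LL_{A,\varpi}\to\LL_{C|\FF_p}\to C[1]$,\\
(ii) $\LL_{A,\varpi}\otimes_Ck\to\LL_{k|\FF_p}\to\LL_{k|A}$,\\
(iii) $\LL_{A,\varpi}\otimes_CC'\to\LL_{A',\varpi}\to\LL_{A'|A}\otimes_{A'}C'$.
\end{lem}
\begin{proof}
For any $C$-algebra $T$, the composition
\[ T[1]\xrightarrow{\pi_A}\LL_{A|\ZZ}\otimes_AT\to\LL_{T|\ZZ} \]
is the canonical map $\LL_{\FF_p|\ZZ}\otimes_{\FF_p} T\to\LL_{T|\ZZ}$, whose cone is $\LL_{T|\FF_p}$. The cone of the second map is $\LL_{T|A}$. The octahedral axiom gives (i) for $T=C$ and (ii) for $T=k$. By uniqueness $\pi_A$ goes to $\pi_{A'}$, and (iii) follows in the same way from $C'[1]\to\LL_{A|\ZZ}\otimes_AC'\to\LL_{A'|\ZZ}\otimes_{A'}C'$.
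\end{proof}

\begin{rem}\label{rem.residue}
Let $k$ be the residue field of $A$ at a prime containing $\varpi$. Since $k|\FF_p$ is separable, $\LL_{k|\FF_p}$ is concentrated in degree $0$, and (ii) gives
\[ \HH_n(\LL_{A,\varpi}\otimes_Ck)=\HH_{n+1}(A,k,k)\quad\text{for } n\geq1. \]
So the case $n=1$, $M=k$ of Definition \ref{def.pair} is exactly the formal regularity of the local ring in the sense of \cite{ABM}. We allow all coefficients because residue fields do not detect the vanishing of a complex. For example, if $(A,\mmm,k)$ is a non-discrete valuation ring of rank one and $\varpi\in\mmm$, then $\mmm/\varpi\mmm$ is a non-zero flat $C$-module whose only fibre is zero. The complex $\LL_{A,\varpi}$ plays a role similar to that of the Frobenius-Witt differentials in T. Saito's regularity criterion for noetherian rings \cite{Sa}.
\end{rem}

By this remark, for $n=1$ and residue field coefficients the map in the next theorem is the one of \cite[Theorem 2.1]{ABM}. There it is shown to be injective assuming only finite flat dimension. For arbitrary coefficients we make a stronger hypothesis, which holds for valuation rings.

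\begin{thm}\label{descent}
Let $(A,\varpi)$ be a pair, $A\to A'$ a faithfully flat homomorphism and $C'=A'/\varpi A'$. Assume that $\HH_n(A,A',M)=0$ for all $n\geq2$ and all $C'$-modules $M$. Then
\[ \HH_n(\LL_{A,\varpi}\otimes_CM)\to\HH_n(\LL_{A',\varpi}\otimes_{C'}M) \]
is injective for all $n\geq1$ and all $C'$-modules $M$. If $A'$ is formally regular along $\varpi$, then $A$ is formally regular along $\varpi$.
\end{thm}
\begin{proof}
By Lemma \ref{lem.triangles}(iii) the kernel is a quotient of $\HH_{n+1}(A,A',M)=0$. For the last assertion, let $N$ be a $C$-module and take $M=N\otimes_CC'$. We obtain $\HH_n(\LL_{A,\varpi}\otimes_CN)\otimes_CC'=0$, and $C\to C'$ is faithfully flat.
\end{proof}

\begin{cor}\label{cor.valuation.regular}
Let $(V,\varpi)$ be a pair, where $V$ is a valuation ring of characteristic zero. Then $V$ is formally regular along $\varpi$.
\end{cor}
\begin{proof}
We can assume that $\varpi$ is not a unit. Let $V'$ be a valuation ring dominating $V$ in an algebraic closure of its fraction field, and let $k'$ be its residue field. By \eqref{eq.GR} and Theorem \ref{descent}, it is enough to show that $\LL_{V',\varpi}=0$.

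The $p$-completion of $V'$ is perfectoid, so $\LL_{V'|\ZZ}\otimes_{V'}V'/pV'=\LL_{(V'/pV')|\FF_p}$ is free of rank one, placed in homological degree $1$ \cite[Proposition 4.19]{BMS}. Thus $\LL_{V',\varpi}$ is the cone of the multiplication by some $c\in C'=V'/\varpi V'$ on $C'[1]$. By Remark \ref{rem.residue},
\[ k'/ck'=\HH_1(\LL_{V',\varpi}\otimes_{C'}k')=\HH_2(V',k',k'). \]
This module vanishes because valuation rings are formally regular \cite[\S1]{ABM}. Hence $c$ is a unit.
\end{proof}

\subsection{Passage to characteristic $p$}

The next two results are absolute versions of the deformation argument in \cite{Bo}. For discrete valuation rings they go back to the theory of close local fields \cite{De}.

\begin{prop}\label{prop.lift}
Let $(A,\varpi)$ be a pair with $A$ countable and formally regular along $\varpi$. Let $m\geq2$ be such that $p\in\varpi^mA$. Then there exists a $t$-adically separated and complete $\FF_p[t]$-algebra $B$, in which $t$ is a non-zero-divisor, together with an isomorphism $B/t^mB\cong A/\varpi^mA$ sending $t$ to $\varpi$.
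\end{prop}
\begin{proof}
The complex $\LL_{A,\varpi}$ is a countable flat module over the countable ring $C$. It is therefore countably presented, and so it has projective dimension at most one \cite[I.3.2]{La}. Since also $\mathrm{Ext}^2_C(C[1],C)=0$, Lemma \ref{lem.triangles}(i) gives
\[ \mathrm{Ext}^2_C(\LL_{C|\FF_p},C)=0. \]

Put $\Lambda_n=\FF_p[t]/(t^n)$, and regard $B_m=A/\varpi^mA$ as a $\Lambda_m$-algebra by $t\mapsto\varpi$. It is flat, since the annihilator of $t$ in $B_m$ is $t^{m-1}B_m$. Suppose that $n\geq m$ and that we have a flat $\Lambda_n$-algebra $B_n$ lifting $B_m$. By \cite[III.2.1.3.3]{Il} and flat base change, the obstruction to lifting $B_n$ to a flat $\Lambda_{n+1}$-algebra lies in
\[ \mathrm{Ext}^2_{B_n}(\LL_{B_n|\Lambda_n},C)=\mathrm{Ext}^2_C(\LL_{C|\FF_p},C)=0. \]
So we obtain a compatible system $\{B_n\}$, and we put $B=\varprojlim B_n$. For $r<m$ let $B_r=B_m/t^rB_m$. By flatness the sequences
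\[ 0\to B_{n-r}\xrightarrow{t^r}B_n\to B_r\to0 \]
are exact, and the transition maps are surjective. Taking the limit in $n$, we see that $t$ is a non-zero-divisor of $B$ and that $B/t^rB=B_r$ for all $r$.
\end{proof}

\begin{cor}\label{cor.companion}
Let $V$ be a countable valuation ring of characteristic zero, $\varpi$ a non-unit of $V$, and $m\geq2$ such that $p\in\varpi^mV$. There exist a valuation ring $B$ of characteristic $p$, an element $0\neq t\in B$, and an isomorphism $B/t^mB\cong V/\varpi^mV$ sending $t$ to $\varpi$.
\end{cor}
\begin{proof}
By Corollary \ref{cor.valuation.regular} we can apply Proposition \ref{prop.lift}. We have to check that the resulting ring $B$ is a valuation ring.

First, every $b\in B-tB$ divides $t$. Indeed, an element of $V$ that is not a multiple of $\varpi$ divides $\varpi$. Since $B/t^2B=V/\varpi^2V$, we get $t=bc+t^2e$ for some $c,e\in B$, and $1-te$ is a unit. Every non-zero element of $B$ has the form $t^rb$ with $b\notin tB$, so it divides a power of $t$. Hence $B$ is a domain.

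Let $t^rb$ and $t^{r'}b'$ be two such elements. If $r<r'$, the first divides $t^{r+1}$ and so it divides the second. If $r=r'$, we can assume that $b$ divides $b'$ in $B/tB=V/\varpi V$. Then $b'\in bB+tB=bB$.
\end{proof}

\subsection{$F$-smoothness}

A ring $R$ is \emph{$p$-quasisyntomic} if it has bounded $p$-power torsion and $\HH_n(\ZZ,R,M)=0$ for all $n\geq2$ and all $R/pR$-modules $M$. Valuation rings are $p$-quasisyntomic by \eqref{eq.GR}. From now on we work in derived $\infty$-categories, and an algebra in such a category is an $E_\infty$-algebra. We need two groups of facts on absolute prismatic cohomology.\\

(P1) (\cite[\S\S7, 12]{BS}, \cite[\S\S4.4, 5.5, 5.6]{BL}.) To a $p$-quasisyntomic ring $R$ one attaches an algebra $\Pri_R$ with a multiplicative decreasing filtration $\NN^{\geq j}\Pri_R$, equal to $\Pri_R$ for $j\leq0$. We denote its graded pieces by $\NN^j_R$. There are also the Hodge-Tate complexes $\HT_R\{n\}$, their Nygaard completions $\HTc_R\{n\}$, and a homomorphism of graded $R$-algebras
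\[ \varphi:\bigoplus_{i\in\ZZ}\NN^i_R\to\bigoplus_{i\in\ZZ}\HT_R\{i\}. \]
All these complexes are $p$-complete and depend only on the $p$-completion of $R$. They are sheaves for the quasisyntomic topology, and so they are determined by their values on quasiregular semiperfectoid rings $T$. For such a ring, $\Pri_T$ is a prism, with invertible ideal $I$ and Frobenius lift $\phi$. The map $\varphi$ is induced by $\phi$, and
\begin{gather*}
\NN^{\geq j}\Pri_T=\phi^{-1}(I^j),\qquad \NN^0_T=T,\qquad \HT_T\{n\}=I^n/I^{n+1},\\
\HTc_T\{n\}=\Big(\varprojlim_j\Pri_T/\NN^{\geq j}\Pri_T\Big)\otimes_{\Pri_T}I^n/I^{n+1}.
\end{gather*}
In particular $\NN^{\geq j}\Pri_R$, $\NN^j_R$ and $\HT_R\{n\}$ are always in $D^{\geq0}$.\\

(P2) (\cite[Theorems 6.3, 12.2 and \S15]{BS}, \cite[\S\S5.1, 5.6]{BL}.) Let $S$ be a $p$-torsion free ring with perfectoid $p$-completion. There exists $\xi\in\NN^{\geq1}\Pri_S$ such that $\phi(\xi)$ generates $I$. For a $p$-quasisyntomic $S$-algebra $R$, the map $\varphi$ identifies $\NN^i_R$ with the $i$th step of the conjugate filtration of $\HT_R\{i\}$. Viewing $\xi$ as an element of degree one, this gives natural isomorphisms of graded $R$-algebras
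\begin{gather*}
\Big(\bigoplus_i\NN^i_R/p\Big)[\xi^{-1}]=\bigoplus_i\HT_R\{i\}/p,\\
\Big(\bigoplus_i\NN^i_R/p\Big)\Big/\xi=\Hdg(R|S):=\bigoplus_{i\geq0}(\wedge^i\LL_{R|S})[-i]/p.
\end{gather*}

\begin{defn}\label{def.Fsmooth} \cite[Definition 4.1]{BM}
Let $R$ be a $p$-quasisyntomic ring, and let $E_i(R)$ be the fibre of $\varphi:\NN^i_R\to\HT_R\{i\}$. The ring $R$ is \emph{$F$-smooth} if\\
(F1) $E_i(R)\otimes_RM\in D^{\geq i+2}$ for all $i\in\ZZ$ and all $R/pR$-modules $M$, and\\
(F2) $\HT_R\{n\}\to\HTc_R\{n\}$ is an isomorphism for all $n\in\ZZ$.
\end{defn}

These conditions depend only on the $p$-completion of $R$. The known cases that enter our proof are the following.

\begin{thm}\label{known}
(i) Discrete valuation rings are $F$-smooth.\\
(ii) Valuation rings of characteristic $p$ are $F$-smooth.
\end{thm}
\begin{proof}
(i) All regular noetherian rings are $F$-smooth \cite[Theorem 4.15]{BM}.\\
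(ii) For such a ring $B$, the complex $\LL_{B|\FF_p}$ is a flat module in degree zero \cite[\S6.5]{GR}, and the inverse Cartier maps $\Omega^i_{B|\FF_p}\to\HH^i(\Omega^*_{B|\FF_p})$ are bijective by Gabber's theorem \cite[Appendix]{KST}. An $\FF_p$-algebra with these two properties is $F$-smooth \cite[Proposition 4.14]{BM}.
\end{proof}

We now replace (F2) by a condition that localizes. The method, based on the class $v$ below, is taken from \cite{BM}. We give the details because we will need the multiplicative structure in section 2.

For the rest of the paper let $S=\ZZ[p^{1/p^\infty}]$ and $S^s=S^{\otimes(s+1)}$ for $s\geq 0$, and for any ring $R$ let $R^s=R\otimes_\ZZ S^s$. The rings $S^s$ are free $\ZZ$-modules with quasiregular semiperfectoid $p$-completion, and the $p$-completion of $S$ is perfectoid. We regard $S^s$ as an $S$-algebra through the first factor. If $R$ is $p$-quasisyntomic, then $R^\bullet$ is the \v{C}ech nerve of a quasisyntomic cover. So each complex in (P1) is the totalization of its values on $R^\bullet$.

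Write $(\Pri_s,I_s)$ for the prism of $S^s$. By (P2), $\HT_{S^s}$ and the $\NN^j_{S^s}$ are $p$-torsion free. Thus $p,\phi(\xi)$ is a regular sequence in $\Pri_s$, and each $\NN^{\geq j}\Pri_s/p$ is an ideal of $\Pri_s/p$. Since $\phi(\xi)\equiv\xi^p$ modulo $p$, the ideal $I_s/p$ is contained in $\NN^{\geq p}\Pri_s/p$. This inclusion defines an element $v$ of bidegree $(j,n)=(p,-1)$ in the ordinary ring
\[ \bigoplus_{j,n\in\ZZ}(\NN^{\geq j}\Pri_s/p)\otimes_{\Pri_s}I_s^n. \]
It is a non-zero-divisor, and it is compatible with the cosimplicial maps. Let $\bG(\ZZ)^s$ be the quotient by $v$, regarded as an algebra filtered by $j$ and graded by $n$. (The transition maps of a filtration are not required to be injective.)

\begin{defn}\label{def.G}
For a $p$-quasisyntomic ring $R$ we define cosimplicial algebras by
\begin{gather*}
\bN(R)^s=\bigoplus_i\NN^i_{R^s}/p,\qquad \bH(R)^s=\bigoplus_n\HT_{R^s}\{n\}/p,\\
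\bG(R)^s=\NN^{\geq *}\Pri_{R^s}\otimes_{\NN^{\geq *}\Pri_s}\bG(\ZZ)^s.
\end{gather*}
The component $\bG^j_n(R)^s$ is the cone of
\begin{equation}\label{eq.v}
v:(\NN^{\geq j-p}\Pri_{R^s}/p)\otimes_{\Pri_s}I_s^{n+1}\to(\NN^{\geq j}\Pri_{R^s}/p)\otimes_{\Pri_s}I_s^{n}.
\end{equation}
We denote by $G^j_n(R)$ the totalization of $\bG^j_n(R)^\bullet$. For $j\leq0$ we have $\bG^j(R)=\bH(R)$. In this way $\bG(R)$ is naturally an $R$-algebra, and $G^j_n(R)$ is a complex of $R$-modules whose cohomology is killed by $p$.
\end{defn}

\begin{lem}\label{lem.G}
(i) There is an element $\theta$ of degree $p$ in $\bN(\ZZ)^s$, compatible with the cosimplicial maps, such that $\varphi(\theta)$ is a unit of $\bH(\ZZ)^s$ and, naturally in $R$ and $s$,
\[ \gr^j\bG_n(R)^s=\mathrm{cone}\big(\theta:\NN^{j-p}_{R^s}/p\to\NN^j_{R^s}/p\big). \]
(ii) The action of $x\in R$ on the left hand side corresponds to the action of $x^p$ on the right hand side.\\
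(iii) $\varprojlim_jG^j_n(R)$ is the fibre of $\HT_R\{n\}/p\to\HTc_R\{n\}/p$.\\
(iv) On $p$-torsion free $p$-quasisyntomic rings, the functors $E_i(-)/p$ and $G^j_n(-)$ commute with filtered colimits and with localization.
\end{lem}
\begin{proof}
(i) The graded pieces of \eqref{eq.v} are modules over $\NN^0_{S^s}/p=S^s/pS^s$. The invertible modules $I_s\otimes_{\Pri_s}S^s/pS^s$ form a descent datum for the faithfully flat homomorphism $\FF_p\to S/pS$, so they have a compatible basis. With this basis $v$ becomes an element $\theta$ giving the stated formula. For each $s$ it is a unit multiple of $\xi^p$, so $\varphi(\theta)$ is a unit by (P2).

(ii) We have to see that $R\to\bG^0_0(R)^s\to\gr^0\bG_0(R)^s=R^s/p$ sends $x$ to $x^p$. By naturality we can assume that $R=\ZZ[x]$. Since $R^s/p$ then embeds in $(\ZZ[x^{1/p^\infty}]\otimes S^s)/p$, we can replace $R^s$ by a quasiregular semiperfectoid ring $T$. Let $y\in\Pri_T$ be a lift of $x\in\NN^0_T$. The image of $x$ in $\HT_T/p$ is the class of $\phi(y)$, which is also the class of $y^p$. This goes to $x^p$ in $\NN^0_T/p$.

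(iii) The limit over $j$ of $\NN^{\geq j}\Pri_{R^s}$ is the fibre of the map from $\Pri_{R^s}$ to its Nygaard completion. In the limit, \eqref{eq.v} is the map induced by the inclusion $I_s^{n+1}\subset I_s^n$. This gives the formula for $R^s$, and we totalize.

(iv) The functor $R\mapsto\Hdg(R^s|S)$ has both properties. By (P2) so do $\bN$ and $\bH$. By (i), (ii) and induction on $j$, so does each $\bG^j_n$. All the terms of these cosimplicial objects are in $D^{\geq-2}$, and therefore totalization commutes with the filtered colimits involved.
\end{proof}

\begin{prop}\label{prop.criterion}
Let $R$ be a $p$-quasisyntomic ring satisfying (F1). The following are equivalent:\\
(i) $R$ is $F$-smooth.\\
(ii) $G^j_n(R)\in D^{\geq j-p}$ for all $j,n\in\ZZ$.
\end{prop}
\begin{proof}
By Lemma \ref{lem.G}(iii) and $p$-completeness, (F2) means that $\varprojlim_jG^j_n(R)=0$ for all $n$. Since $D^{\geq b}$ is closed under limits, (ii) implies (i).

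For the converse, note that $\varphi(\theta):\HT_R\{j-p\}/p\to\HT_R\{j\}/p$ is an isomorphism. So Lemma \ref{lem.G}(i) gives
\[ \gr^jG_n(R)=\mathrm{cone}\big(E_{j-p}(R)/p\to E_j(R)/p\big). \]
The complex $R/p$ has cohomology only in degrees $-1$ and $0$, and this cohomology is killed by $p$. Hence (F1) implies $E_i(R)/p\in D^{\geq i+1}$, and so $\gr^jG_n(R)\in D^{\geq j-p}$. If (F2) holds, then $G^j_n(R)$ is the limit over $l$ of the cones of $G^l_n(R)\to G^j_n(R)$, and all these cones are in $D^{\geq j-p}$.
\end{proof}

\section{Transfer: raw results}

The following theorem will let us move the bounds in (F1) and Proposition \ref{prop.criterion} from characteristic $p$ to mixed characteristic. It involves no regularity hypothesis.

\begin{thm}\label{main}
Let $A$ and $B$ be $p$-quasisyntomic rings, and let $\varpi\in A$ and $t\in B$ be non-zero-divisors. Assume that $p\in\varpi^{p+1}A$ and that there is a ring isomorphism $A/\varpi^{p+1}A\cong B/t^{p+1}B$ sending $\varpi$ to $t$. Then for all $i,j,n\in\ZZ$ there are isomorphisms in the derived category of abelian groups
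\[ (E_i(A)/p)/\varpi\simeq(E_i(B)/p)/t,\qquad G^j_n(A)/\varpi\simeq G^j_n(B)/t. \]
\end{thm}

We treat both statements at once. Let $\bE(R)$ be the arrow $\varphi:\bN(R)\to\bH(R)$, so that $E_i(R)/p$ is the totalization of its fibre in degree $i$. Then $\bE(R)$ is an algebra in the category of cosimplicial arrows of graded complexes, and $\bG(R)$ is an algebra in the category of cosimplicial filtered graded complexes. Tensor products in these categories are the usual graded or filtered ones, computed separately in each cosimplicial degree and at each end of the arrow. In this section $\Phi$ denotes either $\bE$ or $\bG$. In both cases $\Phi(R)$ is naturally an $R$-algebra.

We begin with the standard K\"unneth formula.

\begin{lem}\label{lem.kunneth}
Let $R_3=R_1\otimes_{R_0}R_2$, where the four rings are $p$-quasisyntomic and $\mathrm{Tor}^{R_0}_q(R_1,R_2)=0$ for $q>0$. Then
\[ \Phi(R_1)\otimes_{\Phi(R_0)}\Phi(R_2)\to\Phi(R_3) \]
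is an isomorphism.
\end{lem}
\begin{proof}
We can fix the cosimplicial degree $s$. The functor $\Hdg(-|S)$ takes tensor products of polynomial $S$-algebras to tensor products, and it commutes with sifted colimits of simplicial $S$-algebras. So it preserves derived pushouts, and the formula holds for $R\mapsto\Hdg(R^s|S)$.

A non-negatively graded complex that vanishes modulo $\xi$ is zero. Hence by (P2) the formula holds for $\bN$, and inverting $\xi$ it holds for $\bH$. This is the case $\Phi=\bE$.

A map of filtered complexes is an isomorphism if it is so on the associated graded and on the colimit for $j\to-\infty$. Both operations preserve tensor products. The colimit of $\bG(R)$ is $\bH(R)$, and $\gr\,\bG(R)=\bN(R)\otimes_{\bN(\ZZ)}\gr\,\bG(\ZZ)$. So the case $\Phi=\bG$ follows.
\end{proof}

Next we recall how a grading of $R$ induces a grading of $\Phi(R)$; see \cite{AKN} for a general treatment of graded prismatic cohomology. Let $U=\ZZ[u^{\pm1/p^\infty}]$ be the group algebra of $\ZZ[1/p]$. The map
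\begin{equation}\label{eq.U}
\Phi(\ZZ)\otimes_\ZZ U\to\Phi(U)
\end{equation}
given by the $U$-algebra structure is an isomorphism. For $\bN$ and $\bH$ this follows from (P2), since $\LL_{U|\ZZ}/p=0$. For $\gr\,\bG$ it then follows from Lemma \ref{lem.G}(i) and (ii), since $u^a\mapsto u^{pa}$ permutes the monomial basis of $U$. Therefore it holds for $\bG$.

By Lemma \ref{lem.kunneth} and \eqref{eq.U}, we have $\Phi(R\otimes U^{\otimes r})=\Phi(R)\otimes U^{\otimes r}$ for all $r$. These identifications respect the Hopf algebra structure of $U$, because $R\to\Phi(R)$ is natural. A $\ZZ[1/p]$-grading is the same thing as a coaction of $U$. So if $R$ is a $\ZZ[1/p]$-graded ring, $\Phi(R)$ is naturally a $\ZZ[1/p]$-graded $R$-algebra. We call this new degree the \emph{weight}.

\begin{lem}\label{lem.weights}
Give $z$ weight one, and put
\[ P=\Phi(\ZZ[z]),\qquad P'=\Phi(\ZZ[z]/(z^{p+1})),\qquad Q=P\otimes_{\ZZ[z]}\ZZ[z]/(z). \]
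(i) $P$ and $P'$ vanish in negative weights.\\
(ii) $P\to P'$ is an isomorphism in weights $\leq1$.\\
(iii) $Q$ is concentrated in weights belonging to $[0,1]$.\\
(iv) The homomorphism of algebras $P\to Q$ factors through $P\to P'$.
\end{lem}
\begin{proof}
For (i)--(iii) we can fix the cosimplicial degree $s$. The isomorphisms of (P2) and Lemma \ref{lem.G}(i) are natural in $R$, so they are compatible with the maps induced by a coaction $R\to R\otimes U$.

Consider first $\Hdg(R^s|S)$, where the weight is the usual one. We have
\[ \LL_{R^s|S}=(\LL_{R|\ZZ}\otimes_\ZZ S^s)\oplus(R\otimes_\ZZ\LL_{S^s|S}). \]
For $R=\ZZ[z]$ it follows that
\[ \Hdg(R^s|S)=(\ZZ[z]\oplus\ZZ[z]\,dz[-1])\otimes_\ZZ\Hdg(S^s|S), \]
with $dz$ of weight one and the last factor of weight zero. For $R=\ZZ[z]/(z^{p+1})$, the complex $\LL_{R|\ZZ}$ is free on $dz$ and on one generator of weight $p+1$. We conclude:

(a) for both rings the weights are non-negative;

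(b) the map between the two algebras is an isomorphism in weights $<p+1$;

(c) for $R=\ZZ[z]$ and $r\geq1$, the cone of $z^r$ has weights in $[0,r]$.

\noindent These properties are preserved by cones, extensions and filtered colimits. So by (P2) they hold for $\bN$ and $\bH$. This proves (i)--(iii) for $\bE$, and for $\bG^j$ when $j\leq0$.

By Lemma \ref{lem.G}(i), $\gr^j\bG_n$ is the cone of a map between two components of $\bN$. So it satisfies (a), (b) and (c) for the weights and the action of $z$ coming from $\bN$. By Lemma \ref{lem.G}(ii), in the structure coming from $\bG$ the elements $z$ and $u^a$ act as $z^p$ and $u^{pa}$. In particular, what has weight $w$ for $\bN$ has weight $w/p$ for $\bG$. Then (a) gives (i) for $\gr^j\bG_n$, (b) gives an isomorphism in weights $<(p+1)/p$ and hence (ii), and (c) with $r=p$ gives (iii). By induction on $j$ we obtain (i)--(iii) for all $\bG^j_n$.

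(iv) Among the objects with non-negative weights, those concentrated in weights $>1$ form a tensor ideal. Hence the truncation $X\mapsto\tau X$ to weights $\leq1$ is a symmetric monoidal localization. It takes algebras to algebras, and $X\to\tau X$ is a natural homomorphism of algebras. By (ii) and (iii), $\tau P\to\tau P'$ and $Q\to\tau Q$ are isomorphisms. The factorization is
\[ P\to P'\to\tau P'\simeq\tau P\to\tau Q\simeq Q. \]
It is constructed in the category of diagrams in which $\Phi$ takes its values, so it respects the cosimplicial structure, as well as $\varphi$ or the filtration.
\end{proof}

\noindent \textit{Proof of Theorem \ref{main}.} We fix a factorization $P\to P'\to Q$ as in Lemma \ref{lem.weights} and forget the weights. Regard $A$ as a $\ZZ[z]$-algebra by $z\mapsto\varpi$. Since $\varpi$ is a non-zero-divisor, $A$ and $\ZZ[z]/(z^{p+1})$ are Tor-independent over $\ZZ[z]$. Their tensor product $A/\varpi^{p+1}A$ is killed by $p$, and it is $p$-quasisyntomic by the Jacobi-Zariski exact sequence. By Lemma \ref{lem.kunneth},
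\[ \Phi(A)/\varpi=\Phi(A)\otimes_PQ=(\Phi(A)\otimes_PP')\otimes_{P'}Q=\Phi(A/\varpi^{p+1}A)\otimes_{P'}Q. \]
The last term depends only on the $\ZZ[z]/(z^{p+1})$-algebra $A/\varpi^{p+1}A$. The same computation applies to $B$ with $z\mapsto t$, and therefore
\[ \Phi(A)/\varpi\simeq\Phi(B)/t. \]
Totalization commutes with cones and fibres. Taking $\Phi=\bE$ we get the first isomorphism of the theorem, and taking $\Phi=\bG$ we get the second. \qed

\begin{rem}
It would not be enough to assume $A/\varpi A\cong B/tB$. Take $A=\ZZ_p$, $\varpi=p$ and $B=\FF_p[t]$. The complex $\HT_{\ZZ_p}\{n\}$ is the fibre of multiplication by $n$ on $\ZZ_p$ \cite[\S3.5]{BL}, so $E_{-1}(A)=0$. On the other hand, the Hodge-Tate comparison shows that $\HH^1(E_{-1}(B))$ is a free $B$-module of rank one.
\end{rem}

\section{Transfer: processed results}

\subsection{Valuation rings}

Let $V$ be a valuation ring in which $p$ is neither zero nor a unit. We say that $\varpi\in V$ is \emph{small} if $p\in\varpi^{p+1}V$. Any divisor of a small element is small.

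\begin{prop}\label{prop.small}
Assume that $V$ is countable, and let $\varpi\in V$ be small.\\
(i) $E_i(V)\otimes_VM\in D^{\geq i+2}$ for all $i$ and all $V/\varpi V$-modules $M$.\\
(ii) Multiplication by $\varpi$ is injective on $\HH^a(G^j_n(V))$ for all $j$, $n$ and all $a<j-p$.
\end{prop}
\begin{proof}
We can assume that $\varpi$ is not a unit. Let $B$ and $t$ be given by Corollary \ref{cor.companion} with $m=p+1$. By Theorem \ref{known}(ii), $B$ is $F$-smooth. Thus $E_i(B)/t\in D^{\geq i+2}$ by (F1), and $G^j_n(B)\in D^{\geq j-p}$ by Proposition \ref{prop.criterion}. By Theorem \ref{main} we obtain
\[ (E_i(V)/\varpi)/p\in D^{\geq i+1},\qquad G^j_n(V)/\varpi\in D^{\geq j-p-1}. \]
The second inclusion gives (ii).

The cohomology of $X=E_i(V)/\varpi$ is killed by $p$, so $\HH^{a-1}(X/p)\to\HH^a(X)$ is surjective for all $a$. Hence $X\in D^{\geq i+2}$, which is (i) for $M=V/\varpi V$. The same holds for every divisor of $\varpi$. Over a valuation ring, a finitely presented module is a finite direct sum of cyclic ones. So every $V/\varpi V$-module is a filtered colimit of finite direct sums of modules $V/\varpi'V$ with $\varpi'$ dividing $\varpi$, and (i) follows.
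\end{proof}

\begin{thm}\label{main3}
Every valuation ring is $F$-smooth.
\end{thm}
\begin{proof}
Let $V$ be a valuation ring. If $p$ is a unit, the $p$-completion of $V$ is zero and there is nothing to prove. If $p=0$, we apply Theorem \ref{known}(ii). So we assume that $p$ is neither zero nor a unit. By Proposition \ref{prop.criterion}, we have to prove (F1) and the inclusions $G^j_n(V)\in D^{\geq j-p}$.

The ring $V$ is the filtered union of the countable valuation rings $V\cap K$, where $K$ runs through the finitely generated subfields of its fraction field. For a $p$-torsion free ring $R$ and an $R/pR$-module $M$ we have
\[ E_i(R)\otimes_RM=(E_i(R)/p)\otimes_{R/pR}M. \]
Hence by Lemma \ref{lem.G}(iv) both conditions pass to this union, and we can assume that $V$ is countable.

Let $\qqq$ be the radical of $pV$, which is a prime ideal. Let $W=V_\qqq$, with maximal ideal $\nnn=\sqrt{pW}$. We will see first that $W$ is $F$-smooth.

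If $\nnn$ is principal, the $p$-completion of $W$ is a discrete valuation ring, and Theorem \ref{known}(i) applies. If $\nnn$ is not principal, then $\nnn=\nnn^2$, and so $p\in\nnn^{p+1}$. Since the ideals of $W$ are totally ordered, there exists a small element $\varpi\in\nnn$. It is nilpotent in $W/pW$. Every $W/pW$-module has therefore a finite filtration whose quotients are killed by $\varpi$, and (F1) follows from Proposition \ref{prop.small}(i). For $a<j-p$, the action of $\varpi$ on $\HH^a(G^j_n(W))$ is nilpotent, because this module is killed by $p$. It is also injective, by Proposition \ref{prop.small}(ii). So this module is zero, and $W$ is $F$-smooth.

Now we return to $V$. If $x\in V-\qqq$, then $p$ does not divide $x^{p+1}$, so $x^{p+1}$ divides $p$. Thus all the elements of $V-\qqq$ are small. By Proposition \ref{prop.small}(ii) and Lemma \ref{lem.G}(iv), for $a<j-p$ we have
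\[ \HH^a(G^j_n(V))\subset\HH^a(G^j_n(V))_\qqq=\HH^a(G^j_n(W))=0. \]

It remains to prove (F1) for $V$. Let $M$ be a $V/pV$-module, and let $M_1$, $M_2$ and $M_3$ be the kernel, image and cokernel of $M\to M_\qqq$. The modules $M_1$ and $M_3$ are filtered unions of submodules killed by small elements. So $E_i(V)\otimes_VM_1$ and $E_i(V)\otimes_VM_3$ are in $D^{\geq i+2}$ by Proposition \ref{prop.small}(i). The same is true for
\[ E_i(V)\otimes_VM_\qqq=E_i(W)\otimes_WM_\qqq. \]
The subcategory $D^{\geq i+2}$ is closed under fibres and extensions. From the exact sequences
\[ 0\to M_2\to M_\qqq\to M_3\to0,\qquad 0\to M_1\to M\to M_2\to0 \]
we deduce that it contains $E_i(V)\otimes_VM_2$, and then $E_i(V)\otimes_VM$.
\end{proof}

\begin{cor}\label{cor.prufer}
Every smooth algebra over a Pr\"ufer domain is $F$-smooth.
\end{cor}
\begin{proof}
The local rings of a Pr\"ufer domain are valuation rings. Since Andr\'e-Quillen homology localizes, the domain is $p$-quasisyntomic. By \cite[\S4]{BM}, a $p$-quasisyntomic ring is $F$-smooth if all its local rings are, and a smooth algebra over an $F$-smooth ring is $F$-smooth. So the result follows from Theorem \ref{main3}.
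\end{proof}

\subsection{A result of Bhatt and Mathew}

Let $X$ be a $p$-torsion free scheme and $j:X[1/p]\to X$ the inclusion. For $i\geq0$ and $r\geq1$, the syntomic complex $\ZZ/p^r(i)_X$ of \cite[\S8]{BL} is a complex of \'etale sheaves on $X$, with a comparison map to $Rj_*\mu_{p^r}^{\otimes i}$. The next statement was known for regular schemes \cite{BM} and over valuation rings extending a perfectoid one \cite{Bo}.

\begin{cor}\label{cor.syntomic}
Let $X$ be a smooth scheme over a Pr\"ufer domain of characteristic zero. Then
\[ \mathcal{H}^a(\ZZ/p^r(i)_X)\to R^aj_*\mu_{p^r}^{\otimes i} \]
is an isomorphism for $a<i$. For $a=i$ it is injective, and its image is the image of the symbol map $(\mathcal{O}_X^\times)^{\otimes i}\to R^ij_*\mu_{p^r}^{\otimes i}$.
\end{cor}
\begin{proof}
By \cite[Theorem 1.8]{BM} this holds for every $p$-torsion free $F$-smooth scheme, and $X$ is such a scheme by Corollary \ref{cor.prufer}.
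\end{proof}

\end{document}
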